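\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\sign}{sign}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\title[Quantum Lefschetz for Donaldson's complete intersections]{Quantum Lefschetz in all genera for Donaldson's complete intersections in symplectic manifolds}
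\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Gromov-Witten invariants, in every genus and curve class, of Donaldson's submanifolds of large degree in a closed symplectic manifold. The essential case is real dimension four. There the submanifold can have any finitely presented fundamental group, yet we show that it carries a closed $2$-form which behaves like a holomorphic one. It follows that its Gromov-Witten invariants are those of a single spin curve, and that its only Seiberg-Witten basic classes are plus and minus the canonical class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}

Let $(X,\omega)$ be a closed connected symplectic manifold of real dimension $2n$, with a Hermitian line bundle $L$ whose unitary connection has curvature $-i\omega$.
Fix a Hermitian vector bundle $E$ of rank $m$, $0<m<n$, with a unitary connection.
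For large $k$, Donaldson \cite{Don96} and Auroux \cite{Aur97} constructed sections of
$$E_k := E\otimes L^{k}$$
whose zero loci $Q_k\subset X$ are connected symplectic submanifolds of real dimension $2r$, $r:=n-m$.
We call them {\em Donaldson submanifolds}; the definition is recalled in Section \ref{Review:AH}.
When $E$ is trivial, they are the symplectic counterparts of complete intersections of multidegree $(k,\dots,k)$.
We compute their Gromov-Witten invariants in all genera.

We use the following notations for $Q=Q_k$.
\begin{itemize}
\item The descendant invariants of genus $g$ and class $\beta\in H_2(Q;\ZZ)$ are written $\langle \psi^{a_1}\gamma_1,\dots,\psi^{a_\ell}\gamma_\ell\rangle^Q_{g,\beta}$, where $\gamma_i\in H^*(Q;\QQ)$.
\item When $r=2$, we put $K:=-c_1(Q)$ and $\chi:=\frac{1}{12}\int_Q (c_1^2+c_2)$.
\item A {\em spin curve} $(C,N)$ is a compact connected Riemann surface $C$ with a holomorphic line bundle $N$ and an isomorphism $N^{\otimes 2}\cong K_C$. Its {\em parity} is $h^0(C,N)$ modulo $2$.
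\item The total space of $N$ has a canonical holomorphic $2$-form
$$\sigma_N := \tfrac12\, d(w^2dz) = w\,dw\wedge dz .$$
Here $z$ is a local coordinate on $C$, and $w$ is the fiber coordinate for a frame whose square is $dz$.
\item The local invariants of $(C,N)$ of degree $d$, defined by Lee-Parker \cite{LP07, LP13}, are written $\langle \cdots\rangle^{C,N}_{g,d}$; see Section \ref{Review:spin}.
\end{itemize}

\begin{theo}\label{main}
For every sequence $(Q_k)$ of Donaldson submanifolds there is an integer $k_0$ such that, for $k\geq k_0$, the manifold $Q=Q_k$ has the following properties.
\begin{enumerate}
\item If $r\geq 3$, all descendant invariants of $Q$ with $\beta\neq0$ vanish, in every genus.
\item If $r=2$, then $Q$ contains a connected symplectic surface $C$ dual to $K$, which underlies a spin curve $(C,N)$ of genus $K^2+1$ and parity $\chi$. In every genus, the invariants of $Q$ with $\beta\neq 0$ vanish unless $\beta=d[C]$ for some $d>0$, and
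\begin{equation}\label{MainFormula}
\langle \psi^{a_1}\gamma_1,\dots,\psi^{a_\ell}\gamma_\ell\rangle^Q_{g,d[C]}
=\langle \psi^{a_1}\gamma_1|_C,\dots,\psi^{a_\ell}\gamma_\ell|_C\rangle^{C,N}_{g,d}.
\end{equation}
\item If $r=2$, then $b^+(Q)\geq 3$, and the Seiberg-Witten invariant of $Q$ is nonzero exactly on the canonical spin$^c$ structure and its conjugate.
\end{enumerate}
\end{theo}

Note that $k_0$ does not depend on the genus or on the curve class.
We thus obtain a quantum Lefschetz theorem for all genera at once.

\begin{coro}\label{Lefschetz}
For $k\geq k_0$, consider the descendant invariants of $Q_k$ with insertions from $X$, summed over the classes with a given image in $H_2(X;\QQ)$.
In every genus they are determined by the ring $H^*(X;\QQ)$, its fundamental class, and the Chern classes of $TX$ and $E_k$.
\end{coro}

The {\em quantum Lefschetz principle} asks for the invariants of a zero locus in terms of data on the ambient space.
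For convex bundles on projective manifolds, it holds in genus zero \cite{KKP, CG07}.
For complete intersections in projective spaces, the genus one case was settled by Li-Zinger and Zinger \cite{LZ09, Zin08}, using reduced invariants of symplectic manifolds.
Lee-Oh \cite{LO20} gave an algebraic proof by cosection localization, with the higher genus case as a further aim; see \cite{LLO} for genus two quasimaps.
In arbitrary genus, Fan-Lee \cite{FL19} compute the invariants of an ample hypersurface $Q$ from the ambient theory, but the invariants of $Q$ in classes with $Q\cdot\beta\leq 2g-2$ are needed as input.
Every class lies in this range once $g$ is large.
In all of these results the zero locus is cut out by a holomorphic section.

\smallskip

Property (1) of Theorem \ref{main} is a known dimension count, which we include for completeness; compare \cite{CM07, TZ16}.
The count gives nothing for $r=2$, because the virtual dimension $g-1-K\cdot\beta$ is positive for large $g$.

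\smallskip

Properties (2) and (3) are the new results.
For minimal K\"ahler surfaces of general type with a smooth canonical curve, (3) is due to Witten \cite{Wit94} and (2) to Lee-Parker \cite{LP07}; for the algebraic theory see Kiem-Li \cite{KL13} and Maulik-Pandharipande \cite{MP08}.
Those arguments start from a holomorphic $2$-form.
Our $Q$ is in general not even homotopy equivalent to a K\"ahler surface, since $\pi_1(Q)=\pi_1(X)$ can be any finitely presented group \cite{Gom95}.
Auroux \cite{Aur97} showed that $Q_k$ is unique up to isotopy for large $k$, so its smooth invariants are invariants of $(X,\omega,L,E)$.
Property (3) shows that the Seiberg-Witten invariant retains nothing but a Chern class.

\smallskip

Our main task is to find a replacement for the holomorphic $2$-form, or in algebraic terms, for the cosection.
Three real $2$-forms on an oriented $4$-manifold form a {\em definite triple} if every nontrivial real linear combination of them has positive square at every point; see \cite{Don06}.

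\begin{theo}\label{form}
Let $r=2$ and let $k$ be large. There are a connected symplectic surface $C\subset Q$ dual to $K$, a spin curve structure $(C,N)$, and a closed complex $2$-form $\tau$ on $Q$ such that
\begin{enumerate}
\item[(a)] a neighborhood of $C$ is identified with a neighborhood of the zero section of $N$, on which $\tau=\sigma_N$ and $\omega$ is a K\"ahler form,
\item[(b)] $(\omega,\re\tau,\im\tau)$ is a definite triple on $Q\setminus C$.
\end{enumerate}
\end{theo}

We do not claim that $\tau\wedge\tau=0$ away from $C$; that would make $Q$ a complex surface.
Our method gives no explicit value of $k_0$. It says nothing about small $k$, and in particular nothing about Fano or Calabi-Yau zero loci.

\subsection{Asymptotically holomorphic sections and their limits}\label{Review:AH}

Fix an $\omega$-compatible almost complex structure $J$.
In the $k$-th member of a sequence, all distances, norms and derivatives refer to the metric $\sg_k:=k\,\omega(\cdot,J\cdot)$, or to the metric it induces on a submanifold.
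The closed ball of radius $R$ about $p\in X$ is denoted by $B(p,R)$.
We disregard finitely many members of any sequence, and we often drop the index $k$.

\begin{defi}
A sequence $(s_k)$ of sections or forms is
\begin{itemize}
\item {\em bounded} if $\sup_k\|s_k\|_{C^l}<\infty$ for every $l$,
\item {\em negligible} if $\|s_k\|_{C^l}\to 0$ for every $l$.
\end{itemize}
A sequence of sections is
\begin{itemize}
\item {\em asymptotically holomorphic} if $s_k$ and $k^{1/2}\bar\partial s_k$ are bounded,
\item {\em uniformly transverse} if there is $\eta>0$ such that $\nabla s_k$ has a right inverse of norm at most $1/\eta$ wherever $|s_k|<\eta$.
\end{itemize}
\end{defi}

Uniform transversality is preserved by perturbations which are uniformly small in $C^1$.
We need the following existence theorem.

\begin{theo}[{\cite{Don96, Aur97}, \cite[Theorem 1.1]{Aur01}}]\label{DA}
Let $V_k$ be a finite direct sum of bundles $E'\otimes L^{ak}$, where $E'$ and $a\geq1$ do not depend on $k$.
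Given an asymptotically holomorphic sequence of sections of $V_k$ and $\epsilon>0$, there is a uniformly transverse, asymptotically holomorphic sequence at $C^1$-distance at most $\epsilon$ from it.
\end{theo}

The tangent spaces of the resulting zero locus are $O(k^{-1/2})$-close to complex subspaces. So it is symplectic, with normal bundle isomorphic to $V_k$.
The {\em Donaldson submanifolds} $Q_k$ are the zero loci of a uniformly transverse, asymptotically holomorphic sequence of sections of $E_k$.
For large $k$, the inclusion $Q_k\subset X$ is an isomorphism on $\pi_i$ for $i<r$ \cite{Don96, Aur97}.

We will obtain our estimates by passing to limits, a point of view due to Mohsen \cite{Moh16}.
Choose points $p_k\in X$ and identify $(T_{p_k}X,\sg_k,J)$ with $\CC^n$.
Pull everything back by the exponential map, and trivialize the bundles by parallel transport along rays.
Then, in $C^\infty$ on compact sets,
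\begin{itemize}
\item $\sg_k$, $J$ and $k\omega$ converge to the standard structures of $\CC^n$,
\item the connection of a bundle independent of $k$ converges to the trivial connection,
\item the connection of $L^k$ converges to one whose holomorphic sections are the functions $fe^{-|z|^2/4}$ with $f$ entire.
\end{itemize}
By the Arzel\`a-Ascoli theorem, any finite collection of bounded sequences converges along a subsequence. We call the outcome a {\em limit}.
Limits of asymptotically holomorphic sections are holomorphic, and uniform transversality passes to limits.
Hence the zero loci converge smoothly to closed complex submanifolds of $\CC^n$, and we can also take limits of bounded sequences defined on them.
Finally,
\begin{equation}\label{Principle}
\text{a bounded sequence is negligible if all of its limits vanish.}
\end{equation}
Indeed, otherwise we take for $p_k$ points at which some derivative stays away from zero.

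\subsection{Stable maps to a $4$-manifold vs Stable maps to a spin curve}\label{Review:spin}

As in \cite{LP07}, we work with the virtual class of Li-Tian \cite{LT98}.
It depends only on the almost complex structure near the images of the stable maps, and it is unchanged by deformations for which the moduli space stays compact.

On an oriented Riemannian $4$-manifold, a self-dual $2$-form $a$ defines a skew endomorphism $A_a$ by $\langle A_au,v\rangle=a(u,v)$.
We normalize the inner product of self-dual forms so that $A_aA_b+A_bA_a=-2\langle a,b\rangle$.
If $a$ vanishes nowhere, then $J_a:=A_a/|a|$ is an almost complex structure compatible with $a$, and
\begin{equation}\label{Taming}
b(v,J_av)=\frac{\langle a,b\rangle}{|a|}\,|v|^2 \qquad\text{for every self-dual } b.
\end{equation}

Let $(C,N)$ be a spin curve. Choose a K\"ahler form $\omega_N$ near the zero section of $N$ and a positive function $f$. Consider the almost complex structure
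\begin{equation}\label{LPstructure}
J_{\omega_N+f\re\sigma_N}.
\end{equation}
By \eqref{Taming}, the exact form $\re\sigma_N$ is positive on its complex lines away from the zero section.
So every nonconstant stable map has image in $C$, and the moduli space of degree $d>0$ is the compact space $\Mbar_{g,\ell}(C,d)$.
Integrals over its virtual class are the local invariants $\langle\cdots\rangle^{C,N}_{g,d}$.
They do not depend on $\omega_N$ or $f$, and they are invariant under deformations of $(C,N)$.
This construction is due to Lee \cite{Lee04} and Lee-Parker \cite{LP07, LP13}, who make a particular choice of $f$.

\subsection{Plan of the paper}

In the K\"ahler case, a holomorphic $2$-form on $Q$ arises as the residue of a closed form on $X\setminus Q$.
In our case the latter form is closed only up to a negligible error.
In Section \ref{Sect:Lef}, we prove a Lefschetz theorem with estimates, which removes this error by a negligible correction.
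In Section \ref{Sect:Form}, we take the residue and put it into normal form along its zero curve. This proves Theorem \ref{form}.
In Section \ref{Sect:Pf}, we deform $\omega$ in the direction of $\re\tau$ and deduce Theorem \ref{main} and Corollary \ref{Lefschetz}.

\section{A Lefschetz theorem with estimates}\label{Sect:Lef}

In this section and the next, we assume $r=2$, so that $n=m+2$.
Let $s$ be the section defining $Q$, and put
$$F_k:=\Lambda^{n,0}T^*X\otimes\det E_k .$$
We give $\Lambda^{n,0}T^*X$ a fixed unitary connection. Its metrics for different $k$ differ by constant factors, so $F_k$ is a bundle of the kind allowed in Theorem \ref{DA}.
By adjunction, $c_1(F_k)|_Q=K$.

By Theorem \ref{DA}, choose a uniformly transverse, asymptotically holomorphic section $t$ of $F_k$.
Apply the theorem again to $(s,t)$, with small $\epsilon$, to make all three of $s$, $t$ and $(s,t)$ uniformly transverse.
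The segment between the old and the new $s$ defines an isotopy of symplectic submanifolds. By Moser's theorem, $Q$ has changed only by a symplectomorphism.
We may therefore assume that, for some $0<\eta<1$,
\begin{equation}\label{Trans}
\begin{array}{c}
\text{$\nabla s$, $\nabla t$ and $(\nabla s,\nabla t)$ have right inverses of norm at most $1/\eta$}\\
\text{on $\{|s|<\eta\}$, on $\{|t|<\eta\}$ and on their intersection, respectively.}
\end{array}
\end{equation}

Fix $0<\delta\leq\eta/2$. Let
\begin{itemize}
\item $D:=\{t=0\}$ and $C:=Q\cap D$,
\item $U:=\{|s|\geq\delta\}$, a manifold whose boundary is transverse to $D$,
\item $\cA^j$ be the space of smooth complex $j$-forms on $U$ whose pull-back to $D\cap U$ is zero.
\end{itemize}
No condition is imposed along $\partial U$. The spaces $\cA^j$ form a complex, and they are closed under multiplication by functions.

\begin{prop}\label{Primitive}
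Let $j\geq n+m$. Every negligible sequence of closed forms in $\cA^j$ has a negligible sequence of primitives in $\cA^{j-1}$.
\end{prop}

The diameter of $(X,\sg_k)$ tends to infinity, so a small exact form need not have a small primitive in general.
We will see that in the above degrees the equation can be solved inside balls of bounded radius.

\subsection{Vanishing in the limit}

The next lemma adapts the Morse-theoretic proof of the Lefschetz theorem \cite{AF59, Bot59} to a noncompact setting.

\begin{lemm}\label{Morse}
Let $Z\subset\CC^n$ be a closed complex submanifold of dimension $e$, let $f:Z\to\CC^m$ be holomorphic, and put $u:=|f|\exp(-|z|^2/4)$.
Assume that $|du|\geq\delta$ along $\{u=\delta\}$. Then $Z':=\{u\geq\delta\}$ satisfies
$$H^j_c(Z';\CC)=0\qquad\text{for } j\geq e+m.$$
\end{lemm}

\begin{proof}
Consider the function
$$\phi:=-\log u-\tfrac14\sqrt{1+|z|^2}=-\log|f|+\tfrac14\left(|z|^2-\sqrt{1+|z|^2}\right)$$
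on $Z'$. It has three properties.
\begin{itemize}
\item The sets $\{\phi\geq c\}$ are compact, because $-\log u\leq-\log\delta$.
\item Its gradient points strictly outward along $\partial Z'$, because there
$$\langle\nabla\phi,\nabla u\rangle\leq-|du|^2/\delta+|du|/4<0.$$
\item At each point its Levi form is positive definite on a complex subspace of codimension at most $m-1$. Indeed, the Levi form of $\log|f|$ vanishes on $\{v : df(v)\in\CC f\}$, and $|z|^2-\sqrt{1+|z|^2}$ is strictly convex.
\end{itemize}
These properties are open in the strong $C^2$ topology. We perturb $\phi$ to a Morse function which still has them.

Suppose that the Hessian at a critical point is negative definite on a real subspace $V$. Then the Levi form is negative definite on $V\cap iV$, whose complex dimension is therefore at most $m-1$. It follows that every index is at most $e+m-1$.

An ascending gradient trajectory stays in a compact set. So it either reaches $\partial Z'$ in finite time or converges to a critical point.
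The points of the second kind form a countable union $S$ of interior submanifolds of dimension at most $e+m-1$.
On $Z'\setminus S$ the exit time is continuous, and the flow is a deformation retraction onto $\partial Z'$.
A smooth relative cycle of dimension $i\leq e-m$ can be moved off $S$ by general position, since $i+e+m-1<2e$.
Thus $H_i(Z',\partial Z')=0$ for $i\leq e-m$. We conclude by Lefschetz duality $H^j_c(Z')\cong H_{2e-j}(Z',\partial Z')$.
\end{proof}

In a limit of $(s,t)$, define $U_\infty$, $D_\infty$ and $\cA_\infty^\bullet$ as above.

\begin{coro}\label{LimitExact}
For $j\geq n+m$, every compactly supported closed form in $\cA^j_\infty$ has a compactly supported primitive in $\cA_\infty^{j-1}$.
\end{coro}

\begin{proof}
By \eqref{Trans}, at a point of $\partial U_\infty$ there is a vector $v$ with $\nabla_vs=s/|s|$ and $|v|\leq1/\eta$. At points of $D_\infty$, it can be taken tangent to $D_\infty$.
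So Lemma \ref{Morse} applies to $u=|s|$, both on $\CC^n$ and on $D_\infty$.
Restriction of compactly supported forms from $U_\infty$ to $D_\infty\cap U_\infty$ is surjective. In the resulting exact sequence
$$H_c^{j-1}(D_\infty\cap U_\infty)\to H^j_c(\cA_\infty^\bullet)\to H^j_c(U_\infty),$$
both outer terms vanish.
\end{proof}

\subsection{Primitives on balls}

We first compare the members of a sequence with its limit.

\begin{lemm}\label{Transport}
Fix a limit and $R>0$. Along the subsequence defining the limit, there are diffeomorphisms $\Phi_k$ of $\CC^n$, supported in a fixed ball and converging to the identity in $C^\infty$, such that for $|z|\leq R$,
$$z\in U_\infty\iff\Phi_k(z)\in U_k,\qquad z\in D_\infty\iff\Phi_k(z)\in D_k.$$
\end{lemm}

\begin{proof}
Put $h:=|s|^2-\delta^2$. In the limit, $0$ is a regular value of $h$, of $t$ and of $(h,t)$.
Let $h_\theta$ and $t_\theta$, $\theta\in[0,1]$, interpolate linearly between the limit and the $k$-th member.
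Cover the ball of radius $R+1$ by finitely many small closed balls. We choose them so that, of the two limit functions, those which vanish somewhere on a given ball define a submersion on it.
For these functions, take the vector field $\xi$ of least norm solving the corresponding equations among
$$\partial_\theta h_\theta+\xi h_\theta=0,\qquad\partial_\theta t_\theta+\xi t_\theta=0.$$
Patch these fields by a fixed partition of unity.
The resulting field tends to $0$ in $C^\infty$ as $k\to\infty$. On the ball of radius $R+1$, it solves each equation along the zero set of the corresponding function.
Its time one flow is $\Phi_k$.
\end{proof}

Thus forms supported in a given ball can be transported between $\cA_k^\bullet$ and $\cA_\infty^\bullet$ for large $k$. Transport commutes with $d$, enlarges the radius of the support by at most $1$, and preserves convergence to $0$ in $C^\infty$.

\begin{lemm}\label{Local}
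Let $j\geq n+m$. For every $R$ there is $R'$ with the following property.
Suppose that for each $k$ we are given finitely many closed forms $a_{k,i}\in\cA_k^j$, supported in balls $B(p_{k,i},R)$ and negligible uniformly in $i$.
Then for large $k$ they have primitives in $\cA_k^{j-1}$, supported in $B(p_{k,i},R')$ and negligible uniformly in $i$.
\end{lemm}

\begin{proof}
For a given limit, consider the following Fr\'echet spaces.
\begin{itemize}
\item $\cZ$ : the closed forms in $\cA^j_\infty$ supported in $\{|z|\leq R+1\}$.
\item $\cB_\rho$ : the forms in $\cA^{j-1}_\infty$ supported in $\{|z|\leq\rho\}$ whose differential lies in $\cZ$.
\end{itemize}
By Corollary \ref{LimitExact}, $\cZ$ is the union of the spaces $d\cB_\rho$ over all positive integers $\rho$.
One of them is nonmeager by Baire's theorem, and then equals $\cZ$ by the open mapping theorem. So
\begin{equation}\label{Onto}
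d:\cB_\rho\to\cZ\ \text{ is surjective for some $\rho$.}
\end{equation}

We first make $\rho$ independent of the limit.
We claim that there is $R_1$ such that, for all large $k$ and all $p$, every closed form in $\cA_k^j$ supported in $B(p,R+2)$ has a primitive in $\cA_k^{j-1}$ supported in $B(p,R_1)$.
If not, there are $k_\nu\to\infty$, points $p_\nu$, and such forms with no primitive supported in $B(p_\nu,\nu)$.
Pass to a limit at these points. Statement \eqref{Onto}, with $R+2$ in place of $R$, and transport give primitives in balls of fixed radius. This is a contradiction.

By the claim and transport, $d:\cB_{R_1+1}\to\cZ$ is surjective for every limit. It is therefore open, so a sequence tending to $0$ in $\cZ$ lifts to a sequence tending to $0$.

Put $R':=R_1+2$ and $\|b\|_*:=\sum_l2^{-l}\min(1,\|b\|_{C^l})$.
Let $\epsilon_{k,i}$ be the infimum of $\|b\|_*$ over the primitives $b\in\cA^{j-1}_k$ of $a_{k,i}$ supported in $B(p_{k,i},R')$.
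It remains to show that $\max_i\epsilon_{k,i}\to0$.
Otherwise, choose indices $i_k$ along a subsequence with $\epsilon_{k,i_k}$ bounded away from $0$, and pass to a limit at the points $p_{k,i_k}$.
The transported forms $a_{k,i_k}$ tend to $0$ in $\cZ$. Lifting them and transporting back, we get $\epsilon_{k,i_k}\to0$, a contradiction.
\end{proof}

\subsection{Glueing of the primitives}

\begin{proof}[Proof of Proposition \ref{Primitive}]
For each $k$, choose a maximal set $\{p_i\}$ of points of $X$ at mutual distance at least $1$.
Choose a partition of unity $\{\varphi_i\}$ with $\varphi_i$ supported in $B(p_i,2)$, and with each derivative bounded independently of $i$ and $k$.
The number of points $p_i$ in a ball of radius $R$ has a bound depending only on $R$.

For $q\geq0$, let $\cC_q^j$ be the space of sequences, indexed by large $k$, of formal sums
$$\sum_{i_0,\dots,i_q}a_{i_0\dots i_q}\,[i_0,\dots,i_q],\qquad a_{i_0\dots i_q}\in\cA^j,$$
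such that
\begin{itemize}
\item the coefficients are negligible, uniformly in the indices,
\item for some $R$ independent of $k$ and of the indices, $a_{i_0\dots i_q}$ is supported in $\bigcap_\nu B(p_{i_\nu},R)$.
\end{itemize}
Let $\cC^j_{-1}$ be the space of negligible sequences in $\cA^j$, regarded as multiples of the empty symbol.
Each $\cC_q^\bullet$ is a complex under $d$. We must show that $H^j(\cC^\bullet_{-1})=0$ for $j\geq n+m$.

Define
\begin{align*}
\partial(a\,[i_0,\dots,i_q])&:=\sum_\nu(-1)^\nu a\,[i_0,\dots,\widehat{i_\nu},\dots,i_q],\\
H(a\,[i_0,\dots,i_q])&:=\sum_i\varphi_ia\,[i,i_0,\dots,i_q].
\end{align*}
Both operators preserve the two conditions, because near any point only a bounded number of terms contribute to a given coefficient.
We have $\partial^2=0$, $\partial d=d\partial$ and $\partial H+H\partial=1$.
Let $\cK_q^\bullet\subset\cC_q^\bullet$ be the kernel of $\partial$, so that $\cK^\bullet_{-1}=\cC^\bullet_{-1}$. We obtain exact sequences of complexes
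\begin{equation}\label{SES}
0\to\cK^\bullet_{q+1}\to\cC^\bullet_{q+1}\to\cK^\bullet_q\to0,\qquad q\geq-1.
\end{equation}

For $q\geq0$ and $j\geq n+m$, we have $H^j(\cC_q^\bullet)=0$.
To see this, apply Lemma \ref{Local} to the nonzero coefficients, with centers $p_{i_0}$.
For such a coefficient all the $p_{i_\nu}$ lie within $2R$ of $p_{i_0}$, so the primitives satisfy the support condition with $R'+2R$.

Hence for $j\geq n+m$ the sequences \eqref{SES} give injections
$$H^j(\cK^\bullet_{-1})\hookrightarrow H^{j+1}(\cK^\bullet_0)\hookrightarrow H^{j+2}(\cK^\bullet_1)\hookrightarrow\cdots.$$
These groups are zero once the degree exceeds $2n$.
\end{proof}

\section{Construction of the closed $2$-form}\label{Sect:Form}

In this section we prove Theorem \ref{form}.
The letter $c$ denotes positive constants which depend neither on $k$ nor on $\delta$.
Each estimate holds for $k$ large, where the lower bound on $k$ may depend on $\delta$. The value of $\delta$ is chosen at the end.
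We fix a smooth function $\kappa:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$.

\subsection{The residue of a Bochner-Martinelli form}\label{Residue}

In a local unitary frame of $E_k$, let $s_j$ and $\nabla s_j$ be the components of $s$ and $\nabla s$, and regard $t$ as an $(n,0)$-form. Put
\begin{equation}\label{BM}
\Omega:=t\wedge\frac{1}{|s|^{2m}}\sum_{j=1}^m(-1)^{j-1}\,\bar s_j\bigwedge_{l\neq j}\overline{\nabla s_l}.
\end{equation}
Since $t$ takes values in $\det E_k$, this does not depend on the frame. It is a bounded element of $\cA^{n+m-1}$.

In a limit, we have $s_j=f_je^{-|z|^2/4}$ and $t=t_0e^{-m|z|^2/4}$ with $f_j$ and $t_0$ holomorphic.
Also $\nabla s_j=e^{-|z|^2/4}(df_j+f_j\gamma)$ for a $1$-form $\gamma$ independent of $j$.
The terms containing $\gamma$ cancel in \eqref{BM}, and the limit of $\Omega$ is
$$t_0\wedge\frac1{|f|^{2m}}\sum_j(-1)^{j-1}\bar f_j\bigwedge_{l\neq j}d\bar f_l .$$
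The second factor is the $\bar\partial$-closed Bochner-Martinelli form, and $t_0$ has type $(n,0)$. So the limit is closed, and $d\Omega$ is negligible by \eqref{Principle}.
Its degree is $n+m$. By Proposition \ref{Primitive}, there is a negligible $\mu\in\cA^{n+m-1}$ with
\begin{equation}\label{Closed}
d(\Omega-\mu)=0.
\end{equation}

To take the residue of $\Omega-\mu$, we need a tubular neighborhood of $Q$ adapted to $D$.
On $\{|s|<\eta\}$, let $P_0:E_k\to TX$ be the right inverse of $\nabla s$ of least norm. Where also $|t|<\eta$, let $P_1$ be the right inverse of least norm with values in $\ker\nabla t$. By \eqref{Trans},
$$P:=\kappa(|t|/\eta)P_1+(1-\kappa(|t|/\eta))P_0$$
is a bounded right inverse of $\nabla s$, whose values along $D$ are tangent to $D$.

For $y\in Q$ and $w\in(E_k)_y$ with $|w|\leq\eta/2$, solve
$$\dot x(\theta)=P(w(\theta)),\qquad\nabla_{\dot x}w(\theta)=0,\qquad(x(0),w(0))=(y,w).$$
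Then $s(x(\theta))=\theta\,w(\theta)$.
The map $(y,w)\mapsto x(1)$ is a diffeomorphism of the disc bundle onto $\{|s|\leq\eta/2\}$; its inverse is obtained by solving backward from $(x,s(x))$.
All of its derivatives are bounded independently of $k$.
It identifies $\partial U$ with the sphere bundle $\{|w|=\delta\}$, and it maps the fibers over $C$ into $D$.

Let $\pi_*$ be integration along the spheres $S^{2m-1}$ of this bundle. By \eqref{Closed}, $\pi_*(\Omega-\mu)$ is a closed $2$-form on $Q$. Since $\Omega-\mu\in\cA^{n+m-1}$, its pull-back to $C$ is zero.

We compare it with the following form. Along $Q$, expand $t$ in the coordinates $(y,w)$, and let
$$dw_1\wedge\dots\wedge dw_m\wedge\sigma$$
be the part containing every $dw_j$ and no $d\bar w_j$.
Then $\sigma$ is a $2$-form on $Q$, independent of $\delta$. It has the form $\sigma=\vartheta(t)$ for a bounded complex linear bundle map
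$$\vartheta:F_k|_Q\to\Lambda^2T^*Q\otimes\CC.$$
We have $dw_j=\nabla s_j$ along $Q$. So in every limit, $\vartheta$ becomes the adjunction isomorphism onto $\Lambda^{2,0}T^*Q$. Since $\nabla s$ is bounded, it follows that
\begin{equation}\label{SizeSigma}
c^{-1}|t|\leq|\sigma|\leq c|t|.
\end{equation}

\begin{lemm}\label{FirstForm}
There is a closed complex $2$-form $\tau_0$ on $Q$ whose pull-back to $C$ is zero, and which satisfies $\|\tau_0-\sigma\|_{C^3}\leq c\delta$.
\end{lemm}

\begin{proof}
Over a ball of fixed radius in $Q$, choose a unitary frame of $E_k$ with bounded connection form. Extend it by parallel transport along the paths $x(\theta)$.
In this frame $s=w$ and $\nabla s=dw+\Gamma w$, where $\Gamma$ is a bounded matrix of $1$-forms.

Substitute $w=\delta\zeta$ with $\zeta\in S^{2m-1}$.
The factor following $t$ in \eqref{BM} becomes $\delta^{-m}$ times an $(m-1)$-form depending smoothly on $\delta\in[0,\eta/2]$.
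At $\delta=0$, the purely vertical part of this form is
$$B(\zeta):=\sum_j(-1)^{j-1}\bar\zeta_j\bigwedge_{l\neq j}d\bar\zeta_l.$$
The part of $t$ of vertical degree $\nu$ is divisible by $\delta^\nu$, and it contributes to $\pi_*\Omega$ only if $\nu\geq m$.
Therefore $\pi_*\Omega$ extends smoothly to $\delta=0$, with all derivatives in $(y,\delta)$ bounded independently of $k$.

At $\delta=0$, only $\nu=m$ contributes, with coefficients evaluated on $Q$.
By invariance under $\zeta\mapsto e^{i\theta}\zeta$, only the term $dw_1\wedge\dots\wedge dw_m\wedge\sigma$ survives the integration.
So the value at $\delta=0$ is $b_m\sigma$, where
$$b_m=\pm\int_{S^{2m-1}}d\zeta_1\wedge\dots\wedge d\zeta_m\wedge B(\zeta).$$
By Stokes' theorem, $b_m$ is a nonzero multiple of the volume of the unit ball.
We get $\|\pi_*\Omega-b_m\sigma\|_{C^3}\leq c\delta$.
For fixed $\delta$ the sequence $\pi_*\mu$ is negligible, so $\tau_0:=b_m^{-1}\pi_*(\Omega-\mu)$ has the required properties.
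\end{proof}

\subsection{Normal form along the canonical curve}\label{NormalForm}

We modify $\tau_0$ twice by exact forms, and then check definiteness.

\subsubsection*{First step: vanishing at the points of $C$}

Let $P_2$ be the right inverse of least norm of $\nabla t|_{TQ}$, defined on $Q\cap\{|t|<\eta\}$.
The vector field $\xi:=\kappa(|t|/\eta)P_2(t)$ on $Q$ is bounded and vanishes on $C$. Its linearization along $C$ is the orthogonal projection to the normal bundle.
So at a point of $C$, the Lie derivative $\mathcal L_\xi$ multiplies the component of a form of normal degree $\nu$ by $\nu$.

Put $b:=\tau_0-\sigma$. Its pull-back to $C$ is zero, so along $C$ it only has components with $\nu=1,2$. For both values, $\frac32\nu-\frac12\nu^2=1$. By Cartan's formula, the $1$-form
$$\lambda_0:=\iota_\xi\left(\tfrac32b-\tfrac12\mathcal L_\xi b\right)$$
satisfies $d\lambda_0=b$ at the points of $C$.
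Hence $\tau_1:=\tau_0-d\lambda_0$ is closed, $\tau_1-\sigma$ vanishes at every point of $C$, and
\begin{equation}\label{C1}
\|\tau_1-\sigma\|_{C^1}\leq c\|b\|_{C^3}\leq c\delta .
\end{equation}

A point of $Q$ with $0<|t|<\eta$ is joined to $C$, within $Q$, by a flow line of $-P_2(t/|t|)$ of length at most $|t|/\eta$.
Integrate \eqref{C1} along this path, and use \eqref{C1} directly where $|t|\geq\eta$. With \eqref{SizeSigma}, we obtain
\begin{equation}\label{Relative1}
|\tau_1-\sigma|\leq c\delta|\sigma|\quad\text{on } Q.
\end{equation}

\subsubsection*{Second step: the spin curve}

Let $N\subset TQ|_C$ be the symplectic complement of $TC$.
Give the oriented Euclidean plane bundles $TC$ and $N$ their natural complex structures. Their sum is an $\omega$-compatible complex structure on $TQ|_C$, which becomes the standard one in every limit.

Since $\sigma$ vanishes on $C$, it has a normal derivative
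$$\sigma'=\vartheta\circ\nabla t:N\to\Lambda^2T^*Q\otimes\CC .$$
Let $\sigma''$ be the part of $\sigma'$ which is complex linear in all three arguments. In every limit $\sigma'=\sigma''$. Together with \eqref{Trans}, this gives
\begin{equation}\label{Jet}
|\sigma'-\sigma''|\leq\delta,\qquad|\sigma''|\geq c^{-1}.
\end{equation}
Thus $\nu\otimes\nu'\mapsto\sigma''(\nu)(\nu',\cdot)$ is an isomorphism of complex line bundles $N^{\otimes2}\to K_C$.
We declare a local frame of $N$ to be holomorphic if its square is. This defines the spin structure $N$ on $C$.
By construction, the normal derivative of $\sigma_N$ along the zero section is $\sigma''$.

From now on $k$ is fixed. Let $\rho$ be the norm on $N$ whose area form on the fibers is $k\omega$.
The sum of $\frac i2\partial\bar\partial\rho^2$ and the pull-back of $k\omega|_C$ is a K\"ahler form near the zero section. Along the zero section it agrees with $k\omega$ on $TC\oplus N$.
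By the symplectic neighborhood theorem, we can identify neighborhoods of $C$ in $Q$ and in $N$ so that $k\omega$ is this K\"ahler form, and so that the differential along $C$ is the identity.

The form $\tau_1-\sigma_N$ is closed and vanishes on $C$. By \eqref{C1} and \eqref{Jet}, for sufficiently small $\rho_0>0$ we have
$$|\tau_1-\sigma_N|\leq c\delta\rho,\qquad|\sigma|\geq c^{-1}\rho\qquad\text{on }\{\rho\leq\rho_0\}.$$
Here $\rho_0$ may depend on $k$, but $c$ does not.
After shrinking $\rho_0$, the metric on this set is within a factor $2$ of a connection metric on $N$, for which the fiberwise contractions do not increase lengths.
The homotopy formula for these contractions then gives a primitive $\lambda_1$ of $\tau_1-\sigma_N$ with $|\lambda_1|\leq c\delta\rho^2$. Put
$$\tau:=\tau_1-d\left(\kappa(\rho/\rho_0)\lambda_1\right).$$
This form is closed and equals $\sigma_N$ near $C$, which is condition (a).
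The correction is supported in $\{\rho\leq\rho_0\}$, where its norm is at most $c\delta\rho+c\delta\rho^2/\rho_0\leq2c\delta\rho$. So \eqref{Relative1} gives
\begin{equation}\label{Relative2}
|\tau-\sigma|\leq c\delta|\sigma|\quad\text{on }Q.
\end{equation}

\subsubsection*{Last step: definiteness}

In every limit, $Q$ is a complex surface and the image of $\vartheta$ is $\Lambda^{2,0}$.
So for large $k$ and every $x\in Q\setminus C$, there is an isometry $T_xQ\cong\CC^2$ under which $k\omega$ is within $\delta$ of the standard K\"ahler form, and $\sigma/|\sigma|$ is within $\delta$ of a $(2,0)$-form of norm one.
By \eqref{Relative2}, $\tau/|\sigma|$ is within $c\delta$ of this $(2,0)$-form.

The standard K\"ahler form and the real and imaginary parts of a nonzero $(2,0)$-form are a definite triple, and definiteness is an open condition.
As $c$ does not depend on $k$ or $\delta$, condition (b) holds if we first choose $\delta$ small and then $k$ large.

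\subsection{Topology of the spin curve}\label{Topology}

The surface $C$ is the transverse zero set of $t|_Q$, so it is dual to $K$.
We check that it is connected.
At a critical point of $-\log|t|$ on $Q\setminus C$, we have $|t|\geq\eta$ by \eqref{Trans}.
In any limit at such points the function is strictly plurisubharmonic, so its Hessian has at least two positive eigenvalues.
The same therefore holds at every critical point for large $k$.
After a Morse perturbation, $Q$ is obtained from a tubular neighborhood of $C$ by attaching cells of dimension at least $2$. Since $Q$ is connected, so is $C$.
This completes the proof of Theorem \ref{form}.

\begin{lemm}\label{Parity}
The spin curve $(C,N)$ has genus $K^2+1$ and parity $\chi$.
\end{lemm}

\begin{proof}
We have $\deg N=C\cdot C=K^2$ and $N^{\otimes2}\cong K_C$, which gives the genus.

For the parity we use Rokhlin's congruence in the following form \cite[Chapter XI]{Kir89}.
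Suppose that $Q\setminus C$ has a spin structure which does not extend across $C$.
On the normal circle bundle, it comes from a unique spin structure on $C$ together with the rotation-invariant framing of the fibers. The Arf invariant of this spin structure on $C$ is $(C\cdot C-\sign Q)/8$ modulo $2$.

The definite triple reduces the structure group of $Q\setminus C$ to $SU(2)$, so it determines a spin structure.
Near $C$, this is the one given by the trivialization
$$\sigma_N=\frac{dw}{w}\wedge w^2dz$$
of the canonical bundle. Here $dw/w$ is the rotation-invariant framing, and $w^2dz$ is the square of the tautological section of the pull-back of $N$.
So the spin structure does not extend across $C$, and it induces $N$ on $C$.
The Arf invariant of $N$ is $h^0(C,N)$ modulo $2$ \cite{Ati71, Joh80}.
Finally, $\sign Q=\frac13\int_Q(c_1^2-2c_2)$ gives $(K^2-\sign Q)/8=\chi$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{Sect:Pf}

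\subsection{Localization of holomorphic curves}

Assume $r=2$. Take $\tau$ as in Theorem \ref{form}, and put $\alpha:=\re\tau$.
On $Q\setminus C$, the definite triple spans the bundle of self-dual forms of a unique conformal structure.
Near $C$ this is the conformal structure of the K\"ahler metric, so it extends smoothly over $Q$.
Choose the metric in this class with $|\omega|=1$.
Then $\omega$, $\re\tau$ and $\im\tau$ are linearly independent closed self-dual forms, and hence
\begin{equation}\label{bplus}
b^+(Q)\geq3.
\end{equation}

For every $T\in\RR$, the closed self-dual form $\omega_T:=\omega+T\alpha$ vanishes nowhere. It is therefore symplectic, and deformation equivalent to $\omega$.
Let $J_T:=J_{\omega_T}$. Along $C$, it is the complex structure of $N$.

\begin{lemm}\label{Localization}
For $|T|$ large, every nonconstant $J_T$-holomorphic map $u$ from a compact connected nodal curve satisfies $T\int u^*\alpha\geq0$. Equality holds only if the image of $u$ is $C$.
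\end{lemm}

\begin{proof}
By \eqref{Taming},
$$\alpha(v,J_Tv)=\frac{\langle\alpha,\omega\rangle+T|\alpha|^2}{|\omega_T|}\,|v|^2.$$
On the K\"ahler neighborhood of $C$ we have $\langle\alpha,\omega\rangle=0$. Outside it, $|\alpha|$ is bounded below.
So for $|T|$ large, the coefficient has the sign of $T$ on $Q\setminus C$, and it vanishes on $C$. This gives the inequality.

If equality holds, then $du=0$ on $u^{-1}(Q\setminus C)$. The preimage of a point of $Q\setminus C$ is then open and closed, so it is empty.
\end{proof}

Given $\beta\in H_2(Q;\ZZ)$, we choose $T$ with $|T|$ large and
\begin{equation}\label{Sign}
T\int_\beta\alpha\leq0,
\end{equation}
taking $T>0$ if $\int_\beta\alpha=0$.

\subsection{Property (2) of Theorem \ref{main} : Gromov-Witten invariants}

Let $\beta\neq0$. By deformation invariance, we may compute with $(\omega_T,J_T)$ for $T$ as in \eqref{Sign}.
By Lemma \ref{Localization}, every stable map of class $\beta$ has image $C$.
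So the moduli space is empty in every genus unless $\beta=d[C]$ with $d>0$.

If $\beta=d[C]$, then $\int_\beta\alpha=0$ and $T>0$, and the moduli space is $\Mbar_{g,\ell}(C,d)$.
By condition (a) of Theorem \ref{form}, near $C$ the structure $J_T$ is the structure \eqref{LPstructure} with $f=T$.
The virtual class is therefore the local class of $(C,N)$, which proves \eqref{MainFormula}.
The genus and the parity are given by Lemma \ref{Parity}.

\subsection{Property (3) of Theorem \ref{main} : Seiberg-Witten invariants}

Label the spin$^c$ structures by $e\in H^2(Q;\ZZ)$, with the canonical one at $0$. This labeling is the same for all $\omega_T$.
Conjugation gives $\SW(e)=\pm\SW(K-e)$.
For a closed symplectic $4$-manifold with $b^+>1$, Taubes \cite{Tau94, Tau96} proved that
\begin{itemize}
\item $\SW(0)=\pm1$,
\item if $\SW(e)\neq0$, then for every compatible almost complex structure, $e$ is dual to a finite, possibly empty, sum of holomorphic curves with positive multiplicities.
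\end{itemize}
These results apply by \eqref{bplus}.

Suppose that $\SW(e)\neq0$, and choose $T$ as in \eqref{Sign} for the class dual to $e$.
By Lemma \ref{Localization}, each curve in the sum has image $C$. Hence $e=dK$ with $d\geq0$.
In the same way, $K-e=d'K$ with $d'\geq0$.
Since $C$ has positive area, $K$ is not torsion, and $d+d'=1$. So $e=0$ or $e=K$.

\subsection{Property (1) of Theorem \ref{main} and Corollary \ref{Lefschetz}}

Assume $r\geq3$. For large $k$, there is a nonempty open set of compatible almost complex structures $J'$ on $Q$ which are uniformly close to $J$ on $TQ$.
We have
$$c_1(Q)=\left(c_1(X)-c_1(E)-mk\,c_1(L)\right)|_Q.$$
Represent $c_1(X)-c_1(E)$ by a fixed form on $X$. On $J'$-complex lines it is bounded by $c\,\omega/2\pi$, with $c$ independent of $k$.
So for $mk>c$, the class $\beta$ of a nonconstant $J'$-holomorphic curve satisfies
$$c_1(Q)\cdot\beta\leq(c-mk)\,c_1(L)\cdot\beta\leq c-mk.$$
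For generic $J'$, the simple curves of genus $g$ and class $\beta$ form a manifold of dimension $2(r-3)(1-g)+2c_1(Q)\cdot\beta$; see \cite{Wen10}.
If $mk>c+r-3$, this is negative for all $g$.
Then there are no simple curves, and hence no nonconstant stable maps. This proves (1), and completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{Lefschetz}]
The class of $Q$ in $X$ is $c_m(E_k)$, and $c(TQ)$ is the restriction of $c(TX)/c(E_k)$.
For $\beta=0$, the virtual class is the Euler class of $\EE^\vee\boxtimes TQ$ on $\Mbar_{g,\ell}\times Q$, where $\EE$ is the Hodge bundle. So the claim holds for $\beta=0$, and for $r\geq3$ it follows from (1).

Let $r=2$. Spin curves of given genus and parity form a connected moduli space, whose monodromy on $H^1(C;\ZZ)$ has finite index in the symplectic group.
This monodromy group is Zariski dense. By the invariant theory of the symplectic group, the right-hand side of \eqref{MainFormula} is a polynomial in the degree zero parts of the $\gamma_i$ and the numbers
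$$\int_C\gamma_i,\qquad\int_C\gamma_i\cup\gamma_j .$$
For given $g$, $d$, $a_i$ and degrees of the $\gamma_i$, its coefficients depend only on the genus and the parity.
The class of $C$ in $X$ is $c_m(E_k)(c_1(E_k)-c_1(X))$, and $K^2$ and $\chi$ are Chern numbers of $Q$. So all of these quantities are determined by the stated data.

For $r=1$, the same monodromy argument applies to the Riemann surface $Q$ itself.
\end{proof}

\section*{Notations}

\begin{center}
\small
\begin{tabular}{l|l}
\hline
$E_k$, $F_k$ & $E\otimes L^k$ and $\Lambda^{n,0}T^*X\otimes\det E_k$\\
$n$, $m$, $r$ & $\frac12\dim X$, the rank of $E$, and $\frac12\dim Q=n-m$\\
$\sg_k$, $B(p,R)$ & the rescaled metric and its closed balls\\
$s$, $t$ & asymptotically holomorphic sections of $E_k$ and $F_k$\\
$\eta$ & their transversality constant\\
$Q$, $D$, $C$ & the zero loci of $s$, $t$ and $(s,t)$\\
$U$ & the domain $\{|s|\geq\delta\}$\\
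$\cA^j$ & the $j$-forms on $U$ with zero pull-back to $D\cap U$\\
$\Omega$ & the Bochner-Martinelli form \eqref{BM}\\
$\sigma$ & the $2$-form on $Q$ obtained from $t$ by adjunction\\
$\tau$, $\alpha$ & the closed $2$-form of Theorem \ref{form} and its real part\\
$(C,N)$, $\sigma_N$ & a spin curve and the canonical $2$-form on $N$\\
$\omega_T$, $J_T$ & $\omega+T\alpha$ and its almost complex structure\\
\hline
\end{tabular}
\end{center}

\end{document}
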